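\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{examp}{Example}
\newtheorem{remark}{Remark}

\newcommand\R{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\A{\mathcal A}
\newcommand\C{\mathcal C}
\newcommand\D{\mathcal D}
\newcommand\I{\mathcal I}
\newcommand\J{\mathcal J}
\newcommand\K{\mathcal K}
\newcommand\LL{\mathcal L}
\newcommand\M{\mathcal M}
\newcommand\PP{\mathcal P}
\newcommand\RR{\mathcal R}
\newcommand\V{\mathcal V}
\newcommand\W{\mathcal W}
\newcommand\g{\mathfrak g}
\newcommand\s{\mathfrak s}
\newcommand\p{\partial}
\newcommand\oo{\omega}
\newcommand\vp{\varphi}
\newcommand\ad{\operatorname{ad}}
\newcommand\gr{\operatorname{gr}}
\newcommand\ord{\operatorname{ord}}

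\begin{document}

\title{\bf Composition series of Lie pseudogroups:\\
Cartan's conjecture and\\ the equivalence problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Lie pseudogroup, transitive or not, has a finite composition series near a generic point. Each factor is either abelian, and then given by linear differential equations, or a simple transitive pseudogroup depending on parameters. This yields the Jordan--H\"older theorem conjectured by \'E.~Cartan and proved by Guillemin in the transitive case. We deduce that the construction of an equivalence between formally equivalent geometric structures reduces to ordinary differential equations and linear partial differential equations. In the smooth category, formal equivalence then implies local equivalence on a dense open set for all structures in dimension at most three, and for first order structures in dimension four. Both bounds are sharp.\footnote{Keywords: pseudogroup, Lie equation, Jordan--H\"older series, automorphic system, equivalence, local solvability.}
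\end{abstract}

\section*{Introduction}

The equivalence problem for a pseudogroup has two halves. One first decides whether two objects can be identified formally. This is done with differential invariants, and by the Lie--Tresse theorem finitely many of them generate the rest. Kruglikov and Lychagin proved this for actions on differential equations \cite{KL1} and later in a global form \cite{KL2}; see also \cite{OP}. It then remains to find the transformation. It satisfies a nonlinear overdetermined system, called automorphic because any two solutions differ by a symmetry of the target. This paper is about the second half.

Lie and Vessiot \cite{V} proposed to treat an automorphic system as Galois theory treats an algebraic equation: decompose the symmetry pseudogroup into a series and solve one auxiliary system for each factor (see \cite{Ku} for a recent account). Intransitive pseudogroups cannot be avoided here, since the symmetries of any structure with a non-constant invariant form one.

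Cartan \cite{C} studied the simple infinite groups and conjectured that every infinite group has a Jordan--H\"older decomposition, see \cite{Bl}. Guillemin \cite{Gu1} proved this for transitive Lie algebras. His theory covers an intransitive algebra only when it is an ideal of a transitive one. Morimoto \cite{Mo2} and Kiso \cite{Ki} determined the intransitive algebras that are infinite and primitive on their orbits. There are also algebraic analogues, for differential algebraic groups \cite{Ca,CS}, Ritt's formal groups \cite{NW} and Lie pseudoalgebras \cite{BDK}.

In the smooth category there is a further difficulty: a formally integrable automorphic system can have no solutions \cite{GS,Co}. The classical positive results, listed in \cite{KL1}, concern pseudogroups that are of finite type, analytic and elliptic \cite{Ma}, or transitive and flat \cite{BM,P}. Goldschmidt and Spencer \cite{GoS,Go} used Guillemin's series to analyse the obstructions for transitive analytic pseudogroups.

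We work with arbitrary smooth formally integrable pseudogroups, through their Lie equations. The following results hold near every point of a dense open set.
\begin{itemize}
\item[-] There is a finite composition series. Each factor is a linear differential equation with zero bracket, or a simple transitive pseudogroup depending on parameters (Theorem \ref{series}). There is also a series of normal subequations with abelian or minimal factors, as Cartan conjectured, and the non-abelian factors are unique (Theorem \ref{JH}).
\item[-] Every automorphic system reduces to ordinary differential equations and linear partial differential equations (Theorem \ref{red}). This carries out the programme of Lie and Vessiot.
\item[-] Every automorphic system has smooth solutions if the manifold has dimension at most $3$, or if it has dimension $4$ and the pseudogroup has order one (Theorem \ref{low}). In these cases formally equivalent geometric structures are smoothly equivalent (Theorem \ref{equiv}). In particular, the five-dimensional counterexample of Guillemin and Sternberg \cite{GS} has the least possible dimension among $G$-structures.
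\end{itemize}
We make no claim about singular points, and we do not classify the abelian factors, which can be arbitrary linear systems.

Several ingredients come from earlier work. We use the classification of primitive infinite Lie algebras. Proposition \ref{simple} is a smooth real version of the results of Cartan, Morimoto, Kiso and Cassidy, see also \cite{BCD}; we give a direct proof. The passage to a normal series in \S\ref{S23} adapts a construction of Guillemin. Our cocycles are those of Spencer's nonlinear complex \cite{KS,Ma}, and treating them one factor at a time follows \cite{GoS}.

\section{Lie equations and automorphic systems}

In this section we set up the language. All objects are smooth and all statements are local. A statement holds \emph{after shrinking} if every non-empty open set contains a non-empty connected open subset on which it is true. Such a statement holds near every point of a dense open set.

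\subsection{Linear systems}

Let $E\to M$ be a vector bundle and $J^\infty_yE$ the space of Taylor series of its sections at $y$, with its linearly compact topology. A \emph{system} $\A$ in $E$ is the collection of spaces $\A_y\subset J^\infty_yE$ of formal solutions of a linear differential operator, provided that for every $k$ their $k$-jets form a vector bundle $\A^k$. Actual solutions need not exist.

A \emph{family} along a map $f:N\to M$ is a series
$\xi(x)=\sum_\alpha\xi_\alpha(x)(y-f(x))^\alpha$
with smooth coefficients. A \emph{section} is a family along the identity. The Spencer derivative $D_i\xi$ is the termwise derivative with respect to $x^i$, with $y$ fixed. The $D_i$ commute with each other and with differential operators in $y$, and they obey the Leibniz rule. Hence they preserve families with values in a system. A section $\xi$ is \emph{holonomic}, that is $\xi=j^\infty s$, exactly when $D\xi=0$.

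A linear map between spaces of series is \emph{smooth} if every coefficient of the image is a finite linear combination of coefficients of the argument, depending smoothly on the point.

\begin{lemma}\label{janet}
Let $P$ and $\Phi$ be linear differential operators on $E$. After shrinking, the following hold.
\begin{enumerate}
\item[(a)] The formal kernel $\A$ of $P$ is a system. For all large $l$, the bundles $\A^k$, $k\ge l$, are the prolongations of $\A^l$, and the equations of $\A^l$ are linear combinations of derivatives of $Ps=0$.
\item[(b)] $\Phi(\A)$ is a system, and $\A\to\Phi(\A)$ has a smooth right inverse.
\item[(c)] If $M$ is fibred over $B$, the jets of the restrictions of the elements of $\A$ to the fibres form vector bundles, and the restriction map has a smooth right inverse.
\end{enumerate}
Moreover, a process that repeatedly shrinks the domain and passes to a proper subsystem can be arranged to stop after finitely many steps.
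\end{lemma}

\begin{proof}
This is the Riquier--Janet theory \cite{J}; we recall why smooth coefficients cause no harm. Fix a ranking of the derivatives of the unknowns and complete the equations by cross-differentiation. In each new equation take the highest derivative whose coefficient is not identically zero, and shrink the domain so that this coefficient is invertible. By Dickson's lemma the process ends with a passive system. At every point the parametric derivatives are then free coordinates on the space of formal solutions, and each principal derivative is a smooth combination of lower parametric ones.

For (a) use a ranking compatible with the order. For (b) complete $Ps=0$, $\Phi s=s'$, ranking all derivatives of $s$ above those of $s'$. For (c) rank first by the number of differentiations along $B$, and then by order. The right inverses set the remaining parametric derivatives to zero. For the last claim put each subsystem in passive form. The set of principal derivatives grows strictly, and Dickson's lemma applies again.
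\end{proof}

In particular, intersections and sums of systems are systems after shrinking.

\begin{lemma}\label{der}
Let $\Psi$ be a multilinear differential operator and $\A_1,\dots,\A_r$ systems. If $\Psi(X_1,\dots,X_r)$ has zero constant term for all $y$ and all $X_i\in(\A_i)_y$, then it vanishes identically.
\end{lemma}

\begin{proof}
Each $X_i$ is the value of a section $\xi_i$ of $\A_i$. The coefficients of $\psi=\Psi(\xi_1,\dots,\xi_r)$ satisfy
$(\alpha_i+1)\psi_{\alpha+1_i}=\p_i\psi_\alpha-(D_i\psi)_\alpha$,
and $D_i\psi$ is a sum of expressions of the same kind. Use induction on $|\alpha|$.
\end{proof}

\subsection{Lie equations}

Let $E$ be either $TM$ or a vector bundle with a smooth fibrewise Lie bracket. For $X\in J^\infty_yE$ put $X^\sharp=X(y)\in T_yM$ in the first case and $X^\sharp=0$ in the second.

\begin{dfn}
A \emph{Lie equation} is a system $\LL$ in $E$ such that each $\LL_y$ is a Lie algebra. In the second case we call it a \emph{gauge equation}. A subequation is \emph{normal} if it is an ideal at every point.
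\end{dfn}

A formally integrable pseudogroup $G$ is a sequence of Lie groupoids $G^k$ of jets of local diffeomorphisms that forms a formally integrable differential equation \cite{KL1}; here transitivity is not assumed. Its linearization is a Lie equation in $TM$. For such an equation Lemma \ref{der} gives $\LL_y\subset J^\infty_y\LL^0$. So the distribution $\LL^0$ is integrable, and its leaves are the \emph{orbits}.

Let $\xi$ be a family in $\LL$ along a curve $y(t)$, with $\dot y=\xi^\sharp$. The operator
\begin{equation}\label{conn}
D_t+\ad\xi
\end{equation}
does not lower the order of vanishing, because the two terms that would do so cancel. It is therefore a linear connection on each $J^kE$ along the curve, and it preserves $\LL^k$. For $E=TM$ its parallel transport is the action of the formal diffeomorphisms $g_t$ defined by $\p_tg_t=\xi\circ g_t$, $g_0=\mathrm{id}$. We call these the \emph{flows} of $\LL$. They carry $\LL_{y(0)}$ onto $\LL_{y(t)}$.

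\begin{dfn}
Let $\LL,\bar\LL$ be Lie equations on $M,\bar M$, and $\pi:M\to\bar M$ a submersion. A \emph{quotient map} is a differential operator $\Phi:E\to\pi^*\bar E$ that maps each $\LL_y$ homomorphically onto the pull-back of $\bar\LL_{\pi(y)}$, with $(\Phi X)^\sharp=\pi_*X^\sharp$. We also require that its kernel be a system and that it have a smooth right inverse.
\end{dfn}

Suppose only that $\Phi$ is a homomorphism on $\LL$, compatible with $\sharp$, whose values do not depend on the fibre variables of $\pi$. After shrinking, it is a quotient map onto its image. Indeed, by Lemma \ref{janet} the jets of the image form subbundles of $\pi^*J^k\bar E$. They are stable under $D$ along the fibres, hence constant along the fibres, and so they descend to $\bar M$.

\subsection{Automorphic systems and cocycles}

\begin{dfn}
An \emph{automorphic system} for a Lie equation $\LL$ in $TM$ is a formally integrable equation $\{\PP^k\}$ on local diffeomorphisms $N\to M$ such that the fibre of $\PP^k\to N$ has tangent space $\LL^k\circ p$ at each point $p$.
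\end{dfn}

A formally integrable pseudogroup is automorphic for its own Lie equation. Equivalence problems lead to such systems in \S\ref{S42}. To pass to quotients we use a more flexible notion.

\begin{dfn}
A \emph{cocycle} of $\LL$ is the germ at a point $x_0\in N$ of a map $f:N\to M$ and a form $\oo=\sum\oo_i\,dx^i$, whose coefficients are families in $\LL$ along $f$, such that
\begin{equation}\label{MC}
D_i\oo_j-D_j\oo_i+[\oo_i,\oo_j]=0
\end{equation}
and $\theta=df-\oo^\sharp:TN\to TM$ is surjective.

A \emph{homotopy} is a cocycle on $N\times[0,1]$ with $\theta(\p_t)=0$. It is a \emph{$k$-homotopy} if $\oo(\p_t)$ has zero $k$-jet along $\{x_0\}\times[0,1]$. A cocycle is \emph{trivial} if, for every $k$, a finite chain of $k$-homotopies joins it to a cocycle with $\oo=0$. The equation $\LL$ is \emph{unobstructed} at $y_0$ if all cocycles with $f(x_0)=y_0$ are trivial.
\end{dfn}

In coordinates on $M$ we have $d\theta\equiv0\bmod\theta$. For $E=TM$ this is the constant term of (\ref{MC}), and for gauge equations $d\theta=0$.

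\begin{lemma}\label{coc}
Let $(f,\oo)$ be a cocycle.
\begin{enumerate}
\item[(a)] Let $f_t$ be a deformation of $f$ and $\xi_t$ a family in $\LL$ along it, with $\p_tf_t=\xi_t^\sharp$. There is a unique homotopy starting at $(f,\oo)$ with $\oo(\p_t)=\xi$.
\item[(b)] The cocycle is trivial if its restriction to a submanifold through $x_0$ on which $\theta$ is invertible is trivial.
\item[(c)] Let $E=TM$ and let $\theta$ be invertible. There is a family of formal diffeomorphisms $\sigma_x:(N,x)\to(M,f(x))$ with $D_i\sigma=\oo_i\circ\sigma$. Homotopies correspond to paths $\sigma^t$ with $\p_t\sigma^t\in\LL\circ\sigma^t$, and $k$-homotopies to those that fix the $k$-jet of $\sigma_{x_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The mixed components of (\ref{MC}) read $(D_t+\ad\xi)\oo_i=D_i\xi$. By the properties of (\ref{conn}) this has a unique solution, and the solution lies in $\LL$. The left side of (\ref{MC}) is parallel for (\ref{conn}), by the Bianchi identity, so it stays zero. The form $\theta$ satisfies a linear equation $\p_t\theta=a\theta$, so it stays surjective.

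(b) The distribution $\ker\theta$ is integrable. Choose coordinates $(x',x'')$ centred at $x_0$ in which it is spanned by $\p_{x''}$ and the submanifold is $x''=0$. The pull-back by $(x',x'',t)\mapsto(x',tx'')$ is a $k$-homotopy for every $k$. It joins the cocycle to the pull-back of its restriction.

(c) Write $\sigma_x=\sum\sigma_\alpha(x)h^\alpha$, where $h$ is the increment of $x$. Then $D_i=\p_{x^i}-\p_{h^i}$. Put $e_i=D_i\sigma-\oo_i\circ\sigma$. The equation $\sum h^ie_i=0$ determines $\sigma$ degree by degree from $\sigma_0=f$. By (\ref{MC}), $D_ie_j-D_je_i$ is linear in $e$. So the part of $e$ of lowest degree in $h$ is a closed homogeneous $1$-form annihilated by the Euler field, and it vanishes. Thus $e=0$, and its constant term gives $d\sigma_x=\theta$. For a path with $\p_t\sigma=\xi\circ\sigma$, the form $D\sigma\circ\sigma^{-1}$ satisfies the equation in (a). The last claim follows by uniqueness.
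\end{proof}

\begin{prop}\label{sol}
If $\LL$ is unobstructed at $y_0$, then every jet with target $y_0$ in an automorphic system for $\LL$ is the jet of a solution.
\end{prop}

\begin{proof}
Extend the jet to a smooth family $\sigma$ of formal solutions. For each $k$, the $k$-jet of $D_i\sigma$ is a vertical vector tangent to $\PP^k$. Hence $D_i\sigma=\oo_i\circ\sigma$ with $\oo_i$ in $\LL$, and differentiating gives (\ref{MC}). Take $k$ at least the order of the system and of the given jet. The paths of Lemma \ref{coc}(c) are tangent to $\PP^k$, so they stay in it near $x_0$. When $\oo=0$, the family $\sigma$ is holonomic.
\end{proof}

\section{Composition series}

In this section we describe the simple Lie equations and prove the decomposition theorems.

\subsection{Simple equations}

Let $F$ be $\R$ or $\CC$. A \emph{model} is a Lie group $Q$ over $F$ with a right-invariant structure $\tau$, of one of five types:
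\begin{itemize}
\item[L:] a simple group (absolutely simple if $F=\R$) with its Maurer--Cartan form;
\item[W:] $F^n$, $n\ge1$, with no structure;
\item[S:] $F^n$, $n\ge2$, with a constant volume form;
\item[H:] $F^n$, $n\ge4$, with a constant symplectic form;
\item[K:] a Heisenberg group with its contact distribution.
\end{itemize}
Let $\s$ be the Lie algebra of formal vector fields at a point of $Q$ that preserve $\tau$, holomorphic if $F=\CC$. Put $\s^+=\s$, except in types S and H, where $\s^+$ consists of the fields that preserve $\tau$ up to a constant factor. We use two classical facts.
\begin{enumerate}
\item[(F1)] $\s$ has no closed ideals other than $0$ and $\s$. Its continuous endomorphisms commuting with $\ad\s$ are the scalars $F$. Each of its continuous derivations is $\ad Z$ for a unique $Z\in\s^+$. See \cite{Gu1,Mo1} and \cite[\S6]{BDK}.
\item[(F2)] An infinite-dimensional closed transitive Lie algebra of real formal vector fields, whose isotropy subalgebra is maximal, is formally conjugate to an algebra between $\s$ and $\s^+$, for a model of type W, S, H or K. See \cite{Gu2,MT,Sh}.
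\end{enumerate}
For $F=\CC$, (F1) also holds for real ideals and real-linear maps. Indeed, $[\s,I]$ is a complex ideal for any real ideal $I$, and an endomorphism commuting with $\ad\s$ commutes with $i$ on brackets. The commutator of a derivation with $i$ is such an endomorphism and anticommutes with $i$, so it is zero.

Let $B$ be a manifold and $\V\subset TB\otimes F$ an involutive subbundle. To each $v\in\V$ attach, $F$-linearly and smoothly, a vector field $Z_v$ on the corresponding fibre of $B\times Q$, with Taylor series in $\s^+$. Suppose that the partial connection $\nabla_v=\p_v+\ad Z_v$ is flat.

\begin{dfn}
The \emph{standard simple equation} $\C(\s,\nabla)$ consists, at a point over $b_0\in B$, of the vertical fields $X\in\s[[b-b_0]]$ with $\nabla X=0$. It is called real or complex according to $F$. In type L the algebra $\s$ consists of the left-invariant fields, and we use the same name for the corresponding gauge equation in $B\times\s$.
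\end{dfn}

\begin{prop}\label{simple}
Let $\LL$ be a Lie equation of vertical fields on an open subset of $B\times Q$, whose restriction to every fibre is $\s$. After shrinking, $\LL$ is a standard simple equation. It has no normal subequations other than $0$ and $\LL$ over any connected open set.
\end{prop}

\begin{proof}
By Lemma \ref{der}, $\LL_y\subset\s[[b-b_0]]$. Filter by the order of vanishing along the fibre. Then $\gr^j\LL_y$ is a closed $\s$-submodule of $S^j(T^*B\otimes F)\otimes_F\s$. By (F1) it has the form $A_j\otimes_F\s$. Put $A=A_1$ and $\V=A^\perp$. Since $[\s,\s]$ is dense in $\s$, taking brackets gives
\begin{equation}\label{gr}
\gr^j\LL_y\supset S^jA\otimes_F\s .
\end{equation}

By Lemma \ref{janet}(c), the elements of $\LL_y$ that vanish on the fibre are values of sections $\xi$ with the same property. The space $\V$ consists of the $v$ for which $\p_v\xi$ vanishes on the fibre for all such $\xi$, or equivalently vanishes at $y$. So $\V$ has constant rank after shrinking. Let $z$ be a real coordinate on $Q$. The class of these $\xi$ is stable under $D_z$. Differentiating the condition shows that sections of $\V$ are stable under $\p_z$. Thus $\V$ is a subbundle of $TB\otimes F$.

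Let $v$ be a section of $\V$, and denote restriction to the fibre by a bar. The map $\bar X\mapsto\overline{\p_vX}$, $X\in\LL_y$, is a well-defined continuous derivation of $\s$. It equals $-\ad Z_v(y)$ for a unique $Z_v(y)\in\s^+$. By Lemma \ref{janet}(c) the derivation depends smoothly on $y$, and hence so does $Z_v(y)$. For every section $\xi$ of $\LL$ we have
$$
\overline{\p_v\xi}+[Z_v,\bar\xi]=0 .
$$
Apply $D_z$ and subtract the same identity for $D_z\xi$. We get $[D_zZ_v,\bar\xi]=0$, so $D_zZ_v=0$. Hence $Z_v$ is the Taylor series, along the fibres, of a smooth vertical field. Lemma \ref{der} now gives $\nabla_vX=0$ for all $X\in\LL_y$.

The operator $[\nabla_v,\nabla_w]$ also kills $\LL$. Applied to elements vanishing on the fibre, it shows that $[v,w]\in\V$. The curvature then commutes with $\s$, so it is zero. If $\nabla X=0$, the leading term of $X$ is killed by all $\p_v$ and so lies in some $S^jA\otimes_F\s$. With (\ref{gr}) and the closedness of $\LL_y$, this gives $\LL=\C(\s,\nabla)$.

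Finally, let $\I\ne0$ be a normal subequation. By Lemma \ref{der}, $\I^0\ne0$, so the restriction of $\I$ to each fibre is $\s$. Then $\gr^j\I$ contains $[\s,\gr^j\LL]$, which is dense in $\gr^j\LL$. Hence $\I=\LL$.
\end{proof}

Let $\W\subset T(B\times Q)\otimes F$ be spanned by the fields $\p_v+Z_v$ and, if $F=\CC$, by the antiholomorphic vertical vectors. It is involutive, and $\C(\s,\nabla)$ consists of the vertical formal fields that preserve $\W$ and $\tau$.

We call $\W$ \emph{locally integrable} if its annihilator is spanned by differentials of $F$-valued first integrals. By the Frobenius theorem this holds if $F=\R$ or the data are analytic. By Nirenberg's theorem \cite{Ni} it also holds if $\V+\overline\V$ is an involutive subbundle, because $\W+\overline\W$ is its preimage.

We need the following form of the Darboux theorem.
\begin{itemize}
\item[(D)] Let $Z=0$. Let $\tau'$ be a Maurer--Cartan, volume, symplectic or contact form on the fibres, of the same type as $\tau$, whose coefficients are first integrals of $\W$. Suppose it agrees with $\tau$ on the fibre through $y_0$, or to order $k\ge1$ at $y_0$. Then a change of fibre coordinates by first integrals transforms $\tau'$ into $\tau$ near $y_0$. In the second case the change is the identity to order $k$ at $y_0$.
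\end{itemize}
To see this, integrate $\tau'$ along rays in type L, and use Moser's path $\tau+s(\tau'-\tau)$ in types S, H and K. These procedures involve only algebraic operations, integration along rays in the fibre, and ordinary differential equations. Each of these preserves the class of first integrals.

\begin{prop}\label{normal}
Suppose $\W$ is locally integrable. After a fibrewise change of coordinates, and in types S and H a multiplication of $\tau$ by a function on $B$, we have $Z=0$ with $\tau$ standard. Then $\C(\s,\nabla)$ consists of the fields of $\s$ that depend arbitrarily on a complete set $t^1,\dots,t^r$ of first integrals of $\V$.
\end{prop}

\begin{proof}
Choose first integrals $z'$ of $\W$ that coincide with the standard coordinates on the fibre through $y_0$. In the coordinates $(b,z')$ we have $Z=0$. The restrictions of first integrals to $z'=z'(y_0)$ supply $t^1,\dots,t^r$.

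The connection preserves $\tau$, in types S and H up to a factor depending on $b$. In those types divide $\tau$ by the value at $z'=z'(y_0)$ of a coefficient that equals $1$ in the model. In type K normalize such a coefficient of the contact form to $1$. The coefficients of $\tau$ are now first integrals, and (D) applies.
\end{proof}

\subsection{Existence of a series}

Call a Lie equation \emph{elementary over $B$} if it is a gauge equation on $B$ with zero bracket, or a standard simple equation with base $B$.

\begin{theorem}\label{series}
Let $\LL$ be a Lie equation in $TM$. After shrinking, there is a finite series
$$
\LL=\LL_0\supset\LL_1\supset\dots\supset\LL_m=0
$$
in which $\LL_{i+1}$ is the kernel of a quotient map of $\LL_i$ onto a non-zero elementary equation over a manifold $B_i$, with $\dim B_i<\dim M$.
\end{theorem}

We call this a \emph{composition series}.

\begin{proof}
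If the image and the kernel of a quotient map have such series, then so does its source, by taking preimages.

We also use a selection principle. Let $S\subset\R^a\times\R^c$ be semialgebraic and $\phi:M\to\R^a$ smooth. After shrinking, either all fibres $S_{\phi(y)}$ are empty or they admit a smooth section. Indeed, $\R^a$ is a finite union of Nash submanifolds over each of which $S$ is empty or has a Nash section \cite{BCR}, and $\phi$ maps some open set into one of them.

{\bf 1.} \emph{Gauge equations.} A gauge equation $\A$ on $B$ has a series with factors elementary over $B$. We use induction on the rank of $\g=\A^0$. This is a bundle of Lie algebras, and $\A\subset J^\infty\g$ by Lemma \ref{der}.

By selection, either $\g$ has a subbundle $\mathfrak i$ of proper non-zero ideals, or no fibre has such an ideal. In the first case apply induction to the image and the kernel of $\A\to J^\infty(\g/\mathfrak i)$. In the second case the fibres are one-dimensional or simple. If they are one-dimensional, $\A$ is abelian. There are finitely many real simple algebras of each dimension, so in the simple case selection gives $\g\simeq B\times\s$. Realize $\s$ by left-invariant fields on $Q$ and apply Proposition \ref{simple}.

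{\bf 2.} \emph{Imprimitive orbits.} For $\LL$ in $TM$ we use induction on the dimension $d$ of the orbits. If $d=0$, then $\LL=0$. Call a subspace $V\subset\LL^0_y$ with $0<\dim V<d$ a \emph{block} if $\{X\in\LL_y:X(y)\in V\}$ is a subalgebra. This is an algebraic condition on $V$ and $\LL^1_y$. By selection, either there are no blocks or there is a smooth field of them. Consider the latter case.

Keep the blocks only on a transversal to the orbits. Spread them over a neighbourhood by the successive flows of sections $\xi_1,\dots,\xi_d$ of $\LL$ whose values $\xi_j^\sharp$ are coordinate fields on the orbits. We obtain a distribution $V$ of blocks.

Sections of $\LL^1$ lift to vector fields on the Grassmann bundle of $TM$. The bracket of the lifts of $\xi$ and $\eta$ is the lift of $[\xi,\eta]+D_{\xi^\sharp}\eta-D_{\eta^\sharp}\xi$. So the lifts generate a finitely generated involutive module, which is integrable by Hermann's theorem \cite{He}. A block is invariant under the linear isotropy algebra, so the leaf through it has dimension $d$. The graph of $V$ over an orbit is therefore open in a leaf. This means that
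$$
[X,e](y)\in V_y\quad\text{for all }X\in\LL_y\text{ and all sections }e\text{ of }V.
$$
By Lemma \ref{der}, the elements of $\LL$ preserve $V$ to all orders.

Given sections $e,e'$ of $V$, choose $X,X'\in\LL_y$ with the same values at $y$. From $[X-e,X'-e'](y)=0$ and the block condition we get $[e,e'](y)\in V_y$. Thus $V$ is a foliation, and $\LL$ projects to its local leaf space. The orbits of the image have dimension $d-\dim V$, and those of the kernel have dimension at most $\dim V$. Induction applies.

{\bf 3.} \emph{Finite-dimensional primitive orbits.} Now suppose there are no blocks. Let $B$ be the local space of orbits, so that $\dim B<\dim M$. Let $\RR_y$ be the restriction of $\LL_y$ to the orbit. It is a closed transitive algebra with maximal isotropy subalgebra. By Lemma \ref{janet}(c) its dimension is constant after shrinking.

Suppose this dimension is finite. Then $D$ is a flat connection on the bundle $\RR$ along the orbits. A parallel frame consists of vertical vector fields $e_1,\dots,e_r$ with $[e_i,e_j]=\sum c_{ij}^k(b)e_k$. They define a bundle $\g$ of Lie algebras over $B$. Choose differential operators $\Phi_i$ along the orbits with $\Phi_i(e_j)=\delta_{ij}$. By Lemma \ref{der}, every $X\in\LL_y$ equals $\sum\Phi_i(X)e_i$, and the series $\Phi_i(X)$ depend only on $b$. So $\Phi$ identifies $\LL$ with a gauge equation in $\g$, and Step 1 applies.

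{\bf 4.} \emph{Infinite-dimensional primitive orbits.} Now (F2) applies to each $\RR_y$. Let $\g_y$ be its linear isotropy algebra and $\g'_y=[\g_y,\g_y]$. In the list of models:
\begin{itemize}
\item[-] the commutant of $\g_y$ is $F$;
\item[-] in type K, the images of the elements of $\g'_y$ span the contact hyperplane;
\item[-] in types S and H, the $\g'_y$-invariant skew $F$-multilinear forms of degree $n$, respectively $2$, form a line $\ell_y$ over $F$.
\end{itemize}
The type is determined by the dimensions of the commutant, of $\g'_y$, of the span of its images, and of the second order symbol. So it is constant after shrinking.

We obtain smooth fields along the orbits: a complex structure if $F=\CC$, a hyperplane field in type K, and a line bundle $\ell$ in types S and H. They are preserved by the flows. By Lemma \ref{der} they are preserved by $\LL$ to all orders. An object invariant under a transitive algebra is determined by its value at the origin. Hence their Taylor series along the orbits are formally conjugate to the standard ones. In particular, the complex structure is integrable and the hyperplane field is contact.

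In types S and H choose a nowhere zero section $\Omega_1$ of $\ell$ and write $L_X\Omega_1=\delta(X)\Omega_1$. On the formal orbit at $y$ we have $\Omega_1=e^{h_y}\Omega_y$, where $\Omega_y$ is conjugate to the standard form. Commutators preserve $\Omega_y$, so $\delta([X,Y])=dh_y([X,Y])$ there. The values of commutators span the tangent space to the orbit. Hence $\alpha(y)=dh_y(y)$ is a smooth $1$-form along the orbits. By Lemma \ref{der}, $\delta([X,Y])=\alpha([X,Y])$ identically, so $\alpha$ has Taylor series $dh_y$ along the orbit. Thus $\alpha=dh$ along the orbits for a smooth function $h$. The form $\tau=e^{-h}\Omega_1$ has Taylor series a constant multiple of $\Omega_y$.

The Newlander--Nirenberg and Darboux theorems with parameters now identify $M$ locally with $B\times Q$, in such a way that $\s\subset\RR_y\subset\s^+$. In types W and K we apply Proposition \ref{simple} directly.

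In types S and H we have $L_X\tau=c(X)\tau$, and by Lemma \ref{der} the series $c(X)$ depends only on $b$. So $c$ is a quotient map onto an abelian gauge equation, possibly zero. Its kernel preserves $\tau$ and contains all commutators. Hence the restriction of the kernel to every orbit is $\s$, and Proposition \ref{simple} applies to it.
\end{proof}

\begin{cor}
A non-abelian Lie equation in $TM$ with no non-zero proper normal subequation over any connected open set is, after shrinking, isomorphic to a standard simple equation. \qed
\end{cor}

\begin{examp}
The transformations $(x,u)\mapsto(\phi(x),a(x)u+c(x))$ have a series with the simple factor of type W, given by $\phi$, and two abelian factors, given by $a$ and $c$. These abelian factors cannot be split into finitely many simple ones. Indeed, the equations $c^{(k)}=0$ form an infinite increasing chain of normal subequations in the last factor.
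\end{examp}

\subsection{The Jordan--H\"older theorem}\label{S23}

Let $\I'\subset\I$ be distinct normal subequations of $\LL$. The factor $\I/\I'$ is \emph{minimal} if over no connected open set is there a normal subequation of $\LL$ strictly between them. Two factors are \emph{isomorphic} if they are quotients of one Lie equation by the same normal subequation.

\begin{theorem}\label{JH}
Let $\LL$ be a Lie equation in $TM$. After shrinking, it has a finite series of normal subequations $\LL=\I_0\supset\dots\supset\I_m=0$ in which every factor is abelian or minimal. After shrinking, the non-abelian factors of any two such series are isomorphic in pairs. The same is true of any two composition series.
\end{theorem}

\begin{proof}
By the last claim of Lemma \ref{janet} it suffices, given a normal $\I\ne0$, to find the next term $\I'$.

If over some open set $\I$ has a proper subequation containing $[\I,\I]$, call it $\J$. Otherwise the first factor of a composition series of $\I$ is simple, and we let $\J$ be the kernel of the map onto it. Put
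$$
\J_1=\J,\qquad \J_{s+1}=\{X\in\J_s:[\LL,X]\subset\J_s\}.
$$
These are systems after shrinking. Indeed, let $\Psi$ be an operator defining $\J_s$, and let $\eta$ run over finitely many sections spanning a sufficiently high jet bundle of $\LL$. The constant terms of $\Psi[\eta,X]$ are linear differential equations on $X$. By the recursion in Lemma \ref{der}, their differential consequences say exactly that $\Psi[\LL_y,X]=0$.

By the Jacobi identity and induction, $\J_s$ is normal in $\I$ and $[\J_s,\J_s]\subset\J_{s+1}$. After shrinking, the sequence stabilizes at an equation $\I'$, which is the largest ideal of $\LL$ contained in $\J$.

In the first case $\I'\supset[\I,\I]$, so the factor is abelian. In the second case let $\K$ be normal in $\LL$ over some connected open set, with $\I'\subsetneq\K\subset\I$. Then $\K\not\subset\J$, so $\K+\J=\I$ after shrinking, by simplicity. If $\K+\J_s=\I$, then $\K+\J_{s+1}$ contains $[\I,\I]$ and therefore equals $\I$. Hence $\K=\K+\I'=\I$, and the factor is minimal.

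For uniqueness, take two series $(\LL_i)$ and $(\LL'_j)$ of the same kind. Refine them by the equations $\LL_{i+1}+(\LL_i\cap\LL'_j)$ and $\LL'_{j+1}+(\LL'_j\cap\LL_i)$. By the Zassenhaus lemma, the corresponding factors of the refinements are quotients of $\LL_i\cap\LL'_j$ by the same subequation. An abelian factor is refined into abelian ones. A minimal factor in the first kind of series, or a simple factor in the second, is not refined. This gives the bijection.
\end{proof}

\section{Integration of automorphic systems}

In this section we trivialize a cocycle one factor at a time.

\subsection{Extensions}

\begin{prop}\label{ext}
Let $\Phi:\LL\to\bar\LL$ be a quotient map over $\pi$. If $\bar\LL$ is unobstructed at $\pi(y_0)$ and $\ker\Phi$ is unobstructed at $y_0$, then $\LL$ is unobstructed at $y_0$.
\end{prop}

\begin{proof}
Let $(f,\oo)$ be a cocycle of $\LL$. Then $(\pi f,\Phi\oo)$ is a cocycle of $\bar\LL$. Let $r$ be a smooth right inverse of $\Phi$. Given $k$, choose $l$ such that $r$ at $y_0$ sends series with zero $l$-jet to series with zero $k$-jet.

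Consider an $l$-homotopy of the image, generated by $(\bar f_t,\bar\xi_t)$. Solve the ordinary differential equation
$$
\p_tf_t=(r_{f_t}\bar\xi_t)^\sharp,\qquad \pi f_t=\bar f_t,\qquad f_0=f .
$$
At $x_0$ the solution is constant, so it exists on $[0,1]$ for $x$ near $x_0$. Lemma \ref{coc}(a), with $\xi=r\bar\xi$, gives a $k$-homotopy. By uniqueness it projects to the given one. After finitely many such lifts $\Phi\oo=0$, and we have a cocycle of $\ker\Phi$.
\end{proof}

\subsection{Abelian factors}\label{S32}

Let $\A$ be an abelian gauge equation on $B$, the formal kernel of an operator $P$. By Lemma \ref{coc}(b) we may take $N=B$ and $f=\mathrm{id}$. A cocycle is then a $D$-closed form $\oo$ with values in $\A$.

The recursion of Lemma \ref{coc}(c) gives a section $u$ of $J^\infty E$ with $Du=\oo$. Since $DPu=P\oo=0$, we have $Pu=j^\infty g$ for an ordinary section $g$. Consider the following property of a point $b_0\in B$.
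\begin{itemize}
\item[$(*)$] Whenever $Pu=j^\infty g$, the equation $Ps=g$ has for every $k$ a solution near $b_0$ with the same $k$-jet as $u(b_0)$.
\end{itemize}
Put $\xi=u-j^\infty s$. We see that $(*)$ holds exactly when every closed $\oo$ is, for every $k$, of the form $D\xi$ for a section $\xi$ of $\A$ with zero $k$-jet at $b_0$. So $(*)$ is invariant under isomorphisms of systems by differential operators. It implies that $\A$ is unobstructed at $b_0$, because $\oo-tD\xi$ is a $k$-homotopy from $\oo$ to $0$.

\subsection{Simple factors}

Let $(f,\oo)$ be a cocycle of $\C=\C(\s,\nabla)$. We may assume that $\C$ is realized on $B\times Q$. Indeed, a cocycle of the gauge form gives the cocycle $(f\times\mathrm{id},\oo)$ on $N\times Q$, and a homotopy of the latter restricts over $N\times\{1\}$ to a homotopy of the former.

By Lemma \ref{coc} we may assume that $\theta$ is invertible and that $\oo=D\sigma\circ\sigma^{-1}$. The elements of $\C$ preserve the projection to $B$, the bundle $\W$ and the structure $\tau$. So the pull-backs of these objects by $\sigma$ have zero Spencer derivative. They are thus the Taylor series of a submersion $N\to B$, an involutive bundle $\W'$ and a fibrewise structure $\tau'$ on $N$.

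\begin{prop}\label{simint}
If $\W$ and $\W'$ are locally integrable, then the cocycle is trivial, and the homotopies are obtained from the first integrals by ordinary differential equations. In particular, $\C$ is unobstructed if $F=\R$, or if $\V+\overline\V$ is an involutive subbundle.
\end{prop}

\begin{proof}
Put $\C$ in the form of Proposition \ref{normal}, with fibre coordinates $z$ and $f(x_0)=y_0=(b_0,1)$. The series $z\circ\sigma_{x_0}$ are formal first integrals of $\W'$. So they are power series in a complete set of smooth first integrals. Truncating gives smooth first integrals $z'$ that agree with $z\circ\sigma_{x_0}$ to order $k+1$.

In the coordinates $(b,z')$ the bundle $\W'$ is standard. The coefficients of $\tau'$ are first integrals, since $\W'$ preserves $\tau'$, and $\tau'$ is standard to order $k$ at $x_0$. By (D) there is a diffeomorphism $\vp$ over $B$ that carries $(\W',\tau')$ to $(\W,\tau)$ and has the same $k$-jet as $\sigma_{x_0}$.

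It remains to join $\sigma$ to $j^\infty\vp$. The map $g_x=\sigma_x\circ(j^\infty_x\vp)^{-1}$ is a formal automorphism of $(\W,\tau)$ over $B$, from a point $(b,a_x)$ to a point $(b,a'_x)$. The right translations $R_a$ of $Q$ are automorphisms too.

The linear isotropy group of $\tau$ is a semidirect product of a unipotent group and a group $G_0$ of automorphisms of $(Q,\tau)$. In types L, W, S, H, K the group $G_0$ is respectively trivial, general linear, special linear, symplectic, conformally symplectic. Hence
$$
g_x=R_{a'_x}\circ\lambda_x\circ\exp(\eta_x)\circ R_{a_x}^{-1},\qquad\lambda_x\in G_0,
$$
where $\eta_x$ is the logarithm of a formal automorphism that fixes $(b,1)$ and has unipotent linear part. On each jet level the logarithm is a finite sum, so $\eta_x$ is smooth in $x$. The maps $\exp(s\eta_x)$ are automorphisms for integer $s$, and they depend polynomially on $s$ on each jet level. So they are automorphisms for all $s$.

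At $x_0$ we have $a=a'=1$ and $\lambda=1$, and $\eta$ has zero $k$-jet. Deform $a'_x$ to $a_x$, $\lambda_x$ to $1$ and $\eta_x$ to $0$, linearly in exponential coordinates. We get a path $g^t_x$ of formal automorphisms whose $k$-jet at $x_0$ is constant. The $t$-derivative of $\sigma^t=g^t\circ j^\infty\vp$ is an infinitesimal automorphism, so it lies in $\C\circ\sigma^t$. This is the required $k$-homotopy.

For the last claim, the Frobenius and Nirenberg theorems apply to $\W'$ exactly as to $\W$.
\end{proof}

\subsection{The reduction theorem}

\begin{theorem}\label{red}
Let $\LL$ be a Lie equation in $TM$, with a composition series near $y_0$. Consider any automorphic system for $\LL$ and any of its finite jets with target $y_0$. The construction of a solution with this jet splits into consecutive stages, one for each factor. Besides ordinary differential equations, the stages require only the following.
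\begin{enumerate}
\item For an abelian factor, defined by an operator $P$ on $B$: a solution, with a prescribed finite jet, of a formally solvable linear system $Ps=g$.
\item For a real simple factor: nothing.
\item For a complex simple factor: complete sets of first integrals of two involutive systems of complex vector fields, that is, solutions of two homogeneous linear systems of first order.
\end{enumerate}
In particular, $\LL$ is unobstructed at $y_0$ if its abelian factors satisfy $(*)$ and $\V+\overline\V$ is an involutive subbundle for each of its complex factors.
\end{theorem}

\begin{proof}
Form the cocycle of Proposition \ref{sol}. Trivialize its image in the first factor by \S\ref{S32} or Proposition \ref{simint}. Lift the homotopy as in the proof of Proposition \ref{ext}. The result is a cocycle of $\LL_1$, and we repeat. At the end $\oo=0$, and $f$ is the solution.
\end{proof}

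Stages of the first kind cannot be removed, because a formally integrable system $Ps=g$ is itself automorphic for the translations by $\ker P$.

\begin{remark}
The arguments of \S\S1--3 apply equally to real analytic and to holomorphic data. In the holomorphic category, which is Cartan's setting, only the models over $\CC$ occur, and they play the role of the real ones above. In both categories the linear problems of Theorem \ref{red} are solvable, by the Cartan--K\"ahler theorem.
\end{remark}

\section{Smooth equivalence of geometric structures}

In this section we find the dimensions in which smooth obstructions are absent.

\subsection{Low dimensions}

\begin{theorem}\label{low}
Let $\LL$ be a Lie equation in $TM$. Suppose that $\dim M\le3$, or that $\dim M=4$ and $\LL$ is the formal kernel of a first order operator. Then $\LL$ is unobstructed at every point of a dense open set.
\end{theorem}

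\begin{proof}
An elementary equation over a base of dimension at most $2$ is unobstructed after shrinking. For abelian equations this is Proposition \ref{two} of the Appendix. For complex simple ones, $\V+\overline\V$ has constant rank after shrinking. Its rank is at most $1$ or it is the whole tangent bundle, so it is involutive. The case $\dim M\le3$ now follows from Theorems \ref{series} and \ref{red}.

For $\dim M=4$ we use induction on the orbit dimension $d$. Suppose there are blocks. The projection to the leaf space lives in dimension at most $3$. Its kernel is again defined by first order equations, and has smaller orbits. So Proposition \ref{ext} applies. If there are no blocks and $d\ge2$, then Steps 3 and 4 of Theorem \ref{series} give factors over the orbit space, which has dimension at most $2$.

Let $d=1$. Then $\LL$ consists of the fields $he$, where $e$ spans $\LL^0$ and $h$ is killed by some scalar first order operators. Commutators of such operators again have first order. After shrinking, the operators and their iterated commutators span a bundle closed under commutation. It contains no non-zero operator of order zero, since $\LL^0\ne0$. So it is a flat connection along a foliation. After rescaling $e$, the function $h$ is an arbitrary formal first integral of this foliation.

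We may assume that $e$ is tangent to the foliation everywhere or nowhere. In the first case $\LL$ is isomorphic to the abelian equation of all functions on the leaf space, for which $(*)$ is obvious. In the second case $\LL$ is real simple of type W, by Proposition \ref{simple}.
\end{proof}

\begin{cor}
Let $G$ be a transitive formally integrable pseudogroup on $M$, with $\dim M\le3$, or with $\dim M=4$ and $G$ of order one. Then every jet in an automorphic system for $G$ is the jet of a smooth solution. In particular, $G$ is locally integrable.
\end{cor}

\begin{proof}
Let $y_0$ be an unobstructed point. By Proposition \ref{sol}, applied to $G$ itself, a transformation from $G$ sends any given point to $y_0$. It preserves the Lie equation, so all points are unobstructed.
\end{proof}

\subsection{From formal to smooth equivalence}\label{S42}

A \emph{geometric structure of order $\nu$} is a section $q$ of a natural bundle of order $\nu$ with finite-dimensional fibre. Tensor fields, distributions and $G$-structures have order one. Points of $(M',q')$ and $(M,q)$ are \emph{formally equivalent} if a formal diffeomorphism between them identifies the Taylor series of the structures. No smooth dependence of this diffeomorphism on the point is assumed.

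\begin{theorem}\label{equiv}
Let $q$ be a smooth geometric structure on $M$. Suppose that $\dim M\le3$, or that $\dim M=4$ and $q$ has order one. There is a dense open set $U\subset M$ with the following property. If every point of $(M',q')$ is formally equivalent to a point of $U$, then near every point of a dense open subset of $M'$ there is a smooth local diffeomorphism $\vp$ into $U$ with $\vp^*q=q'$.
\end{theorem}

\begin{proof}
Let $\LL$ be the formal kernel of $X\mapsto L_Xq$. After shrinking, it is an unobstructed Lie equation, and Lemma \ref{janet}(a) holds for some $l\ge\max(\nu,1)$. Choose $k\ge l$ such that $j^k_y(L_Xq)=0$ implies $j^l_yX\in\LL^l$.

Let $\kappa$ assign to a frame of order $k+\nu$ on $M$ the $k$-jet of $q$ in that frame. After shrinking, $\kappa$ has constant rank, since $\ker d\kappa$ is given by $j^k_y(L_Xq)=0$. Let $U$ be the union of the open sets on which all this holds.

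The bundle $\LL^l$ defines a foliation of the space of $l$-frames. Let $I$ be a complete set of its first integrals, that is of differential invariants, in a chart with connected level sets. We have $\ker d\kappa\subset\ker dI$. So $I=H\circ\kappa$ for a smooth map $H$, in a neighbourhood $W$ of any given frame. Countably many such $W$ cover all frames over $U$.

Fix a coordinate chart in $M'$; it identifies jets of maps to $M$ with frames. By Baire's theorem there are an open subset $N$ of the chart and one set $W$ with the following property: the points $x$ that have a formal equivalence with jet in $W$ form a dense subset $N_1\subset N$. Shrinking $N$ around a point of $N_1$, consider the equation
$$
\PP^l:\qquad I(j^l_x\vp)=H(j^k_xq').
$$
Its fibres over $N$ are non-empty connected leaves. A formal equivalence with jet in $W$ is a formal solution of $\PP^l$. Composition with flows of $\LL$ preserves both formal solutions and formal equivalences. Hence every point of $\PP^l$ over $N_1$ is the jet of a formal solution that is also a formal equivalence. By continuity all jets in $\PP^l$ carry $q'$ to $q$. So the solutions of $\PP^l$ are equivalences.

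Suppose that the prolongation $\PP^j$ is a manifold that submerses onto $N$, and that all its points over $N_1$ are jets of formal solutions. The fibres of $\PP^{j+1}\to\PP^j$ are defined by affine equations. The kernel of their linear part is the symbol of $\LL^{j+1}$, so the linear part has constant rank. The equations are consistent on a dense set, hence everywhere. Thus $\PP^{j+1}\to\PP^j$ is an affine bundle. The flows of elements of $\LL$ with zero $j$-jet act transitively on its fibres. So the inductive hypothesis holds for $j+1$.

Therefore $\PP^l$ is formally integrable. Its linearization is $\LL$, so it is an automorphic system. By Proposition \ref{sol} it has a solution near every point of $N$. Since the chart was arbitrary, the theorem follows.
\end{proof}

\subsection{Sharpness}

Let $L$ be the Lewy operator, a left-invariant complex vector field on the three-dimensional Heisenberg group $\mathbb H$. There is a real smooth function $g$ such that $Lu=g$ has no smooth solution on any open set \cite{Le}. The first example is the construction of \cite{GS}, carried out on $\mathbb H$.

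\begin{examp}
On $\mathbb H\times\CC$ consider the maps $(h,u)\mapsto(ah,u+s(h))$, $a\in\mathbb H$. Those with $Ls=0$ form a transitive analytic pseudogroup of order one in dimension $5$. Those with $Ls=g$ form an automorphic system for it, which has no solutions.
\end{examp}

\begin{examp}
The operator $P=L\bar L\bar LL$ is real, because $[L,\bar L]$ is central; it was introduced by Treves \cite{Tr}. The equation $Ps=g$ has no local solutions. The same construction on $\mathbb H\times\R$, with $P$ in place of $L$, gives a transitive analytic pseudogroup of order four in dimension $4$, and an automorphic system for it without solutions.
\end{examp}

In each example the automorphic system expresses the equivalence of two structures that are formally equivalent at all points. Products with translation groups give examples in all higher dimensions. So neither bound in Theorems \ref{low} and \ref{equiv} can be improved.

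\appendix

\section{Linear systems in two variables}

Here we prove the linear statement used in Theorem \ref{low}. The tools are a Newton polygon factorization, as in the Hukuhara--Turrittin theory of ordinary differential equations, and the standard energy estimate.

\begin{prop}\label{two}
A linear system on a manifold of dimension at most $2$ satisfies $(*)$ at every point of a dense open set.
\end{prop}

By adding variables, together with equations saying that the unknowns do not depend on them, we may assume that the dimension is $2$. Denote the coordinates by $(t,x)$.

\subsection{A scalar equation}

\begin{lemma}\label{scalar}
Let $p$ be a scalar differential operator that vanishes identically on no open set. After shrinking the domain to $U$, there is a continuous linear map $R:C_c^\infty(U)\to C^\infty(U)$ with $pR=\mathrm{id}$.
\end{lemma}

\begin{proof}
After shrinking, a linear change of coordinates and division by a function, we have
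$p=\p_t^m+\sum_{j=1}^ma_j(t,x,\p_x)\p_t^{m-j}$ with $\ord a_j\le j$. We may assume $m\ge1$.

{\bf 1.} \emph{Factorization.} Let $\Psi_q$ be the ring of formal pseudodifferential symbols $\sum_{j\le j_0}c_j(t,x)\xi^{j/q}$ in the variable $x$, for $\xi>0$, with smooth complex coefficients. Consider an operator
$$
A=Y^m+\sum b_jY^{m-j},\qquad Y=\p_t-\lambda,\qquad \ord b_j\le j,
$$
with coefficients in $\Psi_q$, where $\lambda$ is a finite sum of terms of orders in $(0,1]$. Call $A$ \emph{reduced} if all $\ord b_j\le0$. We claim that, after shrinking and increasing $q$, the operator $A$ is a product of reduced operators, each with its own $\lambda$.

We use induction on $m$. Let $\mu=\max(\ord b_j/j)$ be positive, and give $Y$ the weight $\mu$. Commutators of symbols lower the order by one, and $[Y,b]$ has order at most $\ord b$. So the associated graded ring is commutative. The leading form of $A$ is $\xi^{m\mu}\chi(Y/\xi^\mu)$, where $\chi(T)\ne T^m$ is a monic polynomial. After shrinking, the roots of $\chi$ are smooth and have constant multiplicities.

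If there are at least two distinct roots, split $\chi$ into coprime monic factors and increase $q$ so that $q\mu$ is an integer. Hensel's successive approximation lifts this to a factorization $A=A'A''$ into operators of the same form. It needs no further shrinking, since each step only inverts the resultant. Induction applies.

Otherwise $\chi=(T-c)^m$ with $c\ne0$. Then $\ord b_1=\mu$, so $q\mu$ is already an integer. Replacing $\lambda$ by $\lambda+c\xi^\mu$ lowers $\mu$ and does not change $q$. This can happen at most $q$ times in a row. The claim follows.

Apply the claim to $p$, for $\xi>0$ and likewise for $\xi<0$. Shrink once more so that, for each of the finitely many $\lambda$, the real part is zero or has a leading coefficient without zeros. Then $\operatorname{Re}\lambda$ is bounded above or bounded below for $|\xi|\ge1$.

{\bf 2.} \emph{A right inverse.} Work near the origin, with $t\in I=[-T,T]$. Realize the formal symbols for $\xi>0$ by pseudodifferential operators on the line, using asymptotic summation and non-negative cut-offs in $x$ and $\xi$. The one-sided bounds on $\operatorname{Re}\lambda$ persist.

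A reduced factor is equivalent to a first order system $\p_t-\lambda+b$, with scalar $\lambda$ and a matrix $b$ of order zero. Its Cauchy problem from a suitable end of $I$ is well posed in every Sobolev space $H^s$ \cite[\S23.1]{Ho}. Compose the solution operators with zero Cauchy data. We obtain a right inverse $R_+$ of the product $p_+$ of the realized factors. The operators
$$
\p_t^jR_+:L^1(I,H^s)\to C(I,H^{s-m}),\qquad j<m,
$$
are bounded uniformly for small $T$. Define $p_-$ and $R_-$ similarly.

Let $\Pi_+$ be the Fourier multiplier in $x$ by a smooth function equal to $0$ for $\xi\le0$ and to $1$ for $\xi\ge1$. Put $\Pi_-=1-\Pi_+$. Let $\rho(x)$ be a cut-off with small support, equal to $1$ near $0$. Then $\rho\,(p\Pi_\pm-\Pi_\pm p_\pm)$ is a polynomial in $\p_t$ of degree less than $m$, whose coefficients are smoothing in $x$. So $R_0=\Pi_+R_++\Pi_-R_-$ satisfies
$$
\rho\,pR_0=\rho+S,\qquad S:L^1(I,L^2)\to C(I,H^s)\ \text{ bounded for all }s.
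$$
The norm of $S$ on $C(I,L^2)$ is $O(T)$, so $1+S$ is invertible for small $T$. Put $h=(1+S)^{-1}g$ and $Rg=R_0h$. Then $pRg=g$ on the open set $U$ where $|t|<T$ and $\rho\equiv1$ nearby.

We have $h=g-Sh\in C(I,H^\infty)$. If $h\in C^j(I,H^\infty)$, then $R_\pm h\in C^{j+m}(I,H^\infty)$ by the equation, and so $Sh\in C^{j+1}(I,H^\infty)$. Thus $Rg$ is smooth. The same estimates show that $R$ is continuous.
\end{proof}

It follows that if $g$ is flat at $b_0\in U$, then for every $k$ the equation $pw=g$ has a solution near $b_0$ with zero $k$-jet. Indeed, cut $g$ off in balls of radius $\varepsilon$ around $b_0$. The resulting functions $g_\varepsilon$ tend to zero in $C^\infty_c(U)$, so the $k$-jets of the solutions $Rg_\varepsilon$ tend to zero. The $k$-jets of all germs of solutions form an affine subspace of a finite-dimensional space. It is closed, so it contains zero.

\subsection{Proof of Proposition \ref{two}}

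Consider the countable ring generated over $\mathbb Q$ by the coefficients of $P$ and their derivatives. By Baire's theorem, any open set contains a point $c$ that is not on the boundary of the zero set of any element of this ring. The germs of these elements at $c$ are zero or invertible, so they generate a differential field $K$. The ring $\D=K[\p_t,\p_x]$ is a Noetherian domain. Let $\M$ be the left $\D$-module presented by $P$.

Choose a free submodule $\M_1\subset\M$ of maximal rank. Then $\M/\M_1$ is a torsion module. After a rational linear change of coordinates, its generators are killed by operators monic in $\p_t$. So it is finitely generated over the principal ideal domain $K[\p_x]$. Its torsion over this ring is a $\D$-submodule $\M_2/\M_1$ of finite dimension over $K$, and $\M/\M_2$ is free over $K[\p_x]$.

Choose bases of $\M_1$ over $\D$, of $\M_2/\M_1$ over $K$ and of $\M/\M_2$ over $K[\p_x]$. Lift them to generators $s_1,s_2,s_3$ of $\M$. The defining relations take the form
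$$
ds_2=A_2s_2+C_2s_1,\qquad \p_ts_3=A_3(\p_x)s_3+C_3(s_1,s_2).
$$
Here $A_2$ is a matrix of $1$-forms and $C_2,C_3$ are differential operators. The two presentations are related by finitely many identities, which hold in a neighbourhood of $c$. So it suffices to prove $(*)$ for the new one.

Let $u=(u_1,u_2,u_3)$ be a family of formal solutions of these equations with right-hand sides $g_2,g_3$. By Borel's lemma choose $s_1$ with Taylor series $u_1(b_0)$. The compatibility condition of the equation for $s_2$ does not involve $s_1$ or $s_2$, because $s_1$ is free and $s_2$ is linearly independent over $K$ modulo $\M_1$. It is thus a condition on $g_2$ alone, and it holds because formal solutions exist. The Frobenius theorem gives $s_2$ with Taylor series $u_2(b_0)$.

Subtract from $s_3$ a function with Taylor series $u_3(b_0)$. It remains to solve $Yw=g$, where $Y=\p_t-A_3(\p_x)$, the function $g$ is flat at $b_0$, and $w$ must have zero $k$-jet. The matrix $Y$ is monic in $\p_t$, so it is invertible over the skew field of fractions of $\D$. Clearing denominators gives $YY'=p\cdot\mathrm{Id}$, for a matrix $Y'$ over $\D$ and a non-zero $p\in\D$. After shrinking, the consequence of Lemma \ref{scalar} solves $pw'=g$ with $w'$ vanishing to any prescribed order. Take $w=Y'w'$. \qed

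\end{document}
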